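\documentclass[oneside,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{mathtools}
\usepackage{amssymb}
\usepackage{amsthm}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{problem}[thm]{Problem}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\Eu}{\mathrm{Eu}}
\newcommand{\GRTM}{\mathrm{GRTM}_{(\bar{1},1)}}
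\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Barc}{Bar}

\begin{document}
\title[The motivic Galois group and the general linear groups]{The motivic Galois group of a ring of $S$-integers and the general linear groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the motivic Galois group of mixed Tate motives over a ring $R$ of $S$-integers is recovered from the rational chains of the groups $\GL_n(R)$, whenever $S$ contains a finite place. This applies to $\Z[\mu_N,1/N]$ for every $N\geq2$. In particular, the level $2$ cyclotomic Grothendieck--Teichm\"uller group is described by the first non-vanishing Steinberg homology of $\GL_n(\Z[1/2])$.
\end{abstract}

\maketitle

\section{Introduction}

Our aim is to describe the motivic Galois group of mixed Tate motives over $\Z[\mu_N,1/N]$, for every $N\geq2$, without using motives. Grothendieck--Teichm\"uller theory gives such a description for $N=1$ and $N=2$, and we first recall these two cases.

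Let $F$ be a number field, $S$ a finite set of places containing the archimedean ones, and $R$ the ring of $S$-integers. We denote by $\cU_R$ and $\cU_F$ the prounipotent parts of the motivic Galois groups of mixed Tate motives over $R$ and over $F$ \cite{DG}. Their rings of functions are graded by the weight, and $\cO(\cU_R)\subset\cO(\cU_F)$. For $R=\Z[\mu_N,1/N]$ we write $\cU_N$. The action on the fundamental groupoid of $\mathbb{G}_m\setminus\mu_N$ gives a homomorphism
\[
\lambda_N:\cU_N\to\GRTM(N)
\]
to the cyclotomic Grothendieck--Teichm\"uller group of Enriquez \cite{Enr}. For $N=1$ the target is Drinfeld's group $\mathrm{GRT}_1$. Brown \cite{Bro} proved that $\lambda_1$ is injective, and its surjectivity was proved recently \cite{OAI,Wil}. Deligne \cite{Del} proved that $\lambda_2$ is injective. Hirose \cite{Hir} proved that it is surjective, using the confluence relations of Hirose and Sato \cite{HS}.

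This approach cannot describe $\cU_N$ in general: Goncharov \cite{Gon} showed that $\lambda_N$ has a kernel when $N\geq5$ is prime. Thus we are led to the following problem.

\begin{problem}\label{prob}
Construct $\cO(\cU_R)$ from the ring $R$, by linear algebra which is finite dimensional in each weight.
\end{problem}

For the field $F$, Kupers, Rudenko and Sierra \cite{KRS1,KRS2} have constructed $\cO(\cU_F)$ from the groups $\GL_n(F)$. It is infinite dimensional in each positive weight. For $R=\Z$, Brown, Chan, Galatius and Payne \cite{BCGP} and Brown, Panzer and Portner \cite{BPP} embedded the motivic Lie algebra into the compactly supported cohomology of the locally symmetric spaces of $\GL_n(\Z)$, and asked whether the image is everything in the relevant degrees. Deng \cite{Den} proved the vanishing of the cohomology of $\SL_n(\Z)$ conjectured by Church, Farb and Putman. We solve Problem \ref{prob} when $S$ contains a finite place.

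Block sum makes $\bigoplus_n C_*(B\GL_n(R);\Q)$ an algebra. The homology of its bar construction is a Hopf algebra $\cH(R)=\bigoplus\cH_{n,d}(R)$, graded by the rank $n$ and the degree $d$. There is a canonical element $e\in\cH_{1,1}(R)$, and we put
\[
\cA(R)\coloneqq\bigoplus_{n\geq0}\cA_n(R),\qquad \cA_n(R)\coloneqq\bigl(\cH(R)/e\cH(R)\bigr)_{n,2n}.
\]
The theorem of \cite{KRS2} gives an isomorphism $\kappa:\cA(F)\simeq\cO(\cU_F)$. Let $\kappa_R$ be its composite with $\cA(R)\to\cA(F)$. We say that $R$ satisfies $(*)$ if
\begin{itemize}
\item $R=\Z[1/2]$, or
\item $|S|\geq5$, and no two real places give the same sign character of $R^\times$.
\end{itemize}
Here $|S|$ counts the archimedean places too. Our main result is as follows.

\begin{thm}\label{thm:main}
Assume that $S$ contains a finite place.
\begin{enumerate}
\item The image of $\kappa_R:\cA(R)\to\cO(\cU_F)$ is equal to $\cO(\cU_R)$.
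\item If $R$ satisfies $(*)$, then $\cA(R)$ is a Hopf algebra and $\kappa_R$ induces an isomorphism
\[
\cU_R\simeq\Spec\cA(R).
\]
Furthermore, $\cH_{n,d}(R)=0$ for $d<2n-1$, and $\cH_{n,2n-1}(R)\simeq\cA_{n-1}(R)$ for $n\geq1$.
\end{enumerate}
\end{thm}

By (1), an element of $\cO(\cU_F)$ is unramified outside $S$ if and only if it comes from the groups $\GL_n(R)$.

\begin{cor}\label{cor:cyc}
For every $N\geq2$, the Hopf algebra $\cO(\cU_N)$ is the image of
\[
\cA(\Z[\mu_N,1/N])\to\cA(\Q(\mu_N)).
\]
If $N=2$, $N=11$ or $N\geq13$, then $\cU_N\simeq\Spec\cA(\Z[\mu_N,1/N])$. In particular,
\[
\GRTM(2)\simeq\Spec\cA(\Z[1/2]).
\]
\end{cor}

For a principal ideal domain the result can be stated with ordinary group homology. Let $\St_n$ be the rational Steinberg module of $\GL_n(F)$.

\begin{thm}\label{thm:St}
Assume that $S$ contains a finite place and that $R$ is a principal ideal domain. Then $H_i(\GL_n(R);\St_n)\simeq\cH_{n,n+i}(R)$. If moreover $R$ satisfies $(*)$, then
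\[
H_i(\GL_n(R);\St_n)\simeq\begin{cases}0&i<n-1,\\ \cO(\cU_R)_{n-1}&i=n-1.\end{cases}
\]
\end{thm}

For example, $H_{n-1}(\GL_n(\Z[1/2]);\St_n)$ is the weight $n-1$ part of the ring of functions on $\GRTM(2)$. For $n\geq2$, its dimension is the Fibonacci number $F_{n-1}$.

\begin{rem}
We add three comments on the scope of these results. First, our description is homological, not by functional equations. It does not decide whether $\mathrm{im}(\lambda_N)=\GRTM(N)$ for any $N>2$, which is the literal problem posed in \cite{Hir}. Second, the preprints \cite{KRS1,KRS2} are used only to make the identification with $\cU_R$. The vanishing statements, the equality of dimensions and Theorem \ref{thm:all} do not depend on them. Third, a hypothesis is needed in Theorem \ref{thm:main} (2), because of cusp forms; see Remark \ref{rem:sharp}.
\end{rem}

Here is an outline of the argument. By a theorem of Blasius, Franke and Grunewald \cite{BFG}, the cohomology of $\GL_n(R)$ consists of invariant differential forms and a cuspidal part $I_n$. The invariant forms are closed under restriction to block diagonal subgroups. They are therefore dual to explicit commutative algebras $A^Y$, indexed by a finite set $\cY$. The cuspidal classes vanish at infinity, so they do not interact with the other classes. From these two facts we obtain a stronger statement, which determines $\cH(R)$ in all degrees.

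\begin{thm}\label{thm:all}
Assume that $S$ contains a finite place. The graded dual of $\cH(R)\otimes\C$ is the free product of the algebras $\Ext_{A^Y}(\C,\C)$ for $Y\in\cY$ and of the tensor algebra on $\bigoplus_n I_n[-1]$.
\end{thm}

The groups $\Ext_{A^Y}(\C,\C)$ are computed in Proposition \ref{prop:Tor}. The factor $Y=\emptyset$ gives the lower bound needed for Theorem \ref{thm:main} (1). Under $(*)$, the other factors live in degrees too high to affect $\cA(R)$.

Several ingredients come from earlier work. The idea of reading the motivic Galois group off the line $d=2n$ is that of \cite{KRS1,KRS2} and \cite{BCGP}, and it builds on the theory of $E_\infty$-cells \cite{GKRW}. For $F=\Q$, the generators $z_J$ of Section \ref{sec:alg} are the analogues of the classes of \cite{BCGP}, and the complex of invariant forms is related to Franke's model \cite{Fra}. The counterpart of \cite{BFG} for fields is due to Borel and Yang \cite{BY}. Scalamandre \cite{Sca} has used the cohomology of $S$-arithmetic groups to study high-degree cohomology of congruence subgroups.

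The sections are arranged as follows. Section \ref{sec:bar} defines $\cA(R)$ and states what we use about motives. Section \ref{sec:review} reviews the cohomology of $\GL_n(R)$. Section \ref{sec:alg} studies the algebras $A^Y$. Section \ref{sec:two} shows that $\Z[1/2]$ has no cuspidal cohomology in small rank. Section \ref{sec:proof} contains the proofs of the results stated above.

\section{The bar construction of the general linear groups}\label{sec:bar}

In this section $R$ is either a ring of $S$-integers or the field $F$. Put $\Gamma_n\coloneqq\GL_n(R)$. Block sum makes $\bigsqcup_{n\geq0}B\Gamma_n$ a simplicial monoid. Its normalized rational chains form a differential graded algebra $C(R)$, by means of the Eilenberg--Zilber shuffle map. The bar construction $\Barc C(R)$ is spanned by the words
\[
[c_1|\cdots|c_r]\qquad(c_i\in C_{q_i}(B\Gamma_{n_i}),\ n_i\geq1).
\]
This word has \emph{length} $r$, \emph{rank} $n=\sum n_i$ and \emph{degree} $d=r+\sum q_i$. We call $d-2n$ its \emph{excess}.

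\begin{defn}
We denote by $\cH(R)$ the homology of $\Barc C(R)$, and by $e\in\cH_{1,1}(R)$ the class of the base point of $B\Gamma_1$. We denote by $\cA(R)$ the excess zero part of $\cH(R)/e\cH(R)$.
\end{defn}

The monoid above is the classifying space of a symmetric monoidal groupoid. Hence $C(R)$ is an $E_\infty$-algebra, and over $\Q$ it can be replaced, functorially in $R$, by a commutative differential graded algebra. Therefore $\cH(R)$ is a graded-commutative Hopf algebra, connected with respect to the rank, whose coproduct is deconcatenation. Its indecomposables of bidegree $(n,d)$ form the $E_\infty$-homology group $H^{E_\infty}_{n,d-1}$ of the general linear groups of $R$, and the coproduct induces the Lie cobracket on these groups. Note that $\cA_1(R)=H_1(R^\times;\Q)=R^\times\otimes\Q$.

\begin{lem}\label{lem:hopf}
Let $\cJ\subset\cH(R)$ be a bigraded Hopf subalgebra containing $e$.
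\begin{enumerate}
\item The map $\cJ/e\cJ\to\cH(R)/e\cH(R)$ is injective.
\item Assume that $\cJ$ vanishes in excess $<-1$. Then $\cJ/e\cJ$ vanishes in negative excess, its excess zero part is a Hopf algebra, and multiplication by $e$ gives an isomorphism
\[
(\cJ/e\cJ)_{n,2n}\simeq\cJ_{n+1,2n+1}.
\]
\end{enumerate}
\end{lem}

\begin{proof}
The algebra $\cJ$ is free graded-commutative \cite{MM}. The element $e$ has rank one, so it is indecomposable and primitive, and it has odd degree. Thus the kernel of multiplication by $e$ on $\cJ$ is $e\cJ$. An element of $\cJ\cap e\cH(R)$ is killed by $e$, which proves (1).

Multiplication by $e$ embeds $\cJ/e\cJ$ into $\cJ$ and lowers the excess by one. Under the assumption of (2), it follows that $\cJ/e\cJ$ vanishes in negative excess. Hence the excess $-1$ part of $\cJ$ lies in $e\cJ$, which gives the isomorphism. Finally, the coproduct of $\cJ/e\cJ$ preserves the total excess, so it preserves the excess zero part.
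\end{proof}

We use the following theorem for fields.

\begin{thm}[Kupers--Rudenko--Sierra {\cite[\S7.3]{KRS2}}]\label{thm:KRS}
Let $F$ be a number field. The motivic realization of \cite{KRS1} is an isomorphism of graded Lie coalgebras from $\bigoplus_{n\geq1}H^{E_\infty}_{n,2n-1}$ of the general linear groups of $F$ to the indecomposables of $\cO(\cU_F)$. In weight one it is the usual identification with $F^\times\otimes\Q$.
\end{thm}

We will see in Proposition \ref{prop:low} that $\cH(F)$ vanishes in excess $<-1$. By Lemma \ref{lem:hopf}, $\cA(F)$ is then a commutative Hopf algebra whose indecomposables are the groups in Theorem \ref{thm:KRS}. A prounipotent group is determined by its Lie algebra, so we get the isomorphism of Hopf algebras $\kappa:\cA(F)\simeq\cO(\cU_F)$.

Now let $R$ be a ring of $S$-integers, and let $r_1$ and $r_2$ be the numbers of real and complex places. By Borel's theorem, the Lie algebra of $\cU_R$ is free with $b_m$ generators in weight $m$, where
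\begin{equation}\label{eq:bm}
b_1=|S|-1,\qquad b_m=r_2\quad(m\text{ even}),\qquad b_m=r_1+r_2\quad(m\geq3\text{ odd})
\end{equation}
(see \cite[\S\S1--2]{DG}). We put $a(n)\coloneqq\dim\cO(\cU_R)_n$, so that $\sum_n a(n)t^n=(1-\sum_m b_mt^m)^{-1}$.

\begin{lem}\label{lem:unram}
A graded Hopf subalgebra of $\cO(\cU_F)$ whose weight one part lies in $R^\times\otimes\Q$ is contained in $\cO(\cU_R)$.
\end{lem}

\begin{proof}
Let $V$ be the annihilator of $R^\times\otimes\Q$ in the weight one part of the Lie algebra of $\cU_F$. By \cite[\S1]{DG}, a mixed Tate motive over $F$ is defined over $R$ if and only if each of its subquotients which is an extension of $\Q(k)$ by $\Q(k+1)$ has its class in $R^\times\otimes\Q$. This means that $V$ acts trivially. Thus $\cU_R$ is the quotient of $\cU_F$ by the normal subgroup generated by $V$. The given subalgebra corresponds to a quotient of $\cU_F$ in which $V$ vanishes, and this quotient factors through $\cU_R$.
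\end{proof}

\section{Review of the cohomology of $S$-arithmetic groups}\label{sec:review}

From now on $R$ is a ring of $S$-integers, and the set $S_f$ of finite places in $S$ is not empty. Cohomology is taken with complex coefficients.

\subsection{Invariant forms}

For an archimedean place $v$, let $P_n(v)$ be the space of positive definite Hermitian matrices $Z_v$ of size $n$ over $F_v$. Fix $v_0\in S_f$, and put
\[
X_n\coloneqq\prod_{v\mid\infty}P_n(v)\times\mathbb{R}^{S_f\setminus\{v_0\}}\qquad(n\geq1).
\]
This space is contractible. An element $g\in\GL_n(F)$ acts by $Z_v\mapsto gZ_v\,{}^t\bar g$, and by $t_v\mapsto t_v+\log|\det g|_v$ on the last factor. Block sum of matrices and addition of the $t_v$ give associative equivariant maps
\begin{equation}\label{eq:sum}
X_a\times X_b\to X_{a+b}.
\end{equation}

Let $\Xi$ be the set of pairs $\xi=(v,m)$ such that
\begin{itemize}
\item $m=1$ and $v\in S\setminus\{v_0\}$, or
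\item $m\geq2$ and $v$ is complex, or
\item $m\geq3$ is odd and $v$ is real.
\end{itemize}
We call $m$ the weight of $\xi$. By \eqref{eq:bm}, there are $b_m$ elements of weight $m$. Define a closed $\GL_n(F)$-invariant form of degree $2m-1$ on $X_n$ by
\[
\omega_\xi\coloneqq\begin{cases}\mathrm{tr}\bigl((Z_v^{-1}dZ_v)^{2m-1}\bigr)&v\mid\infty,\\ dt_v&v\in S_f.\end{cases}
\]
It vanishes if $m>n$. Its pullback by \eqref{eq:sum} is $\omega_\xi\otimes1+1\otimes\omega_\xi$. Fix an order on $\Xi$. For a finite subset $J\subset\Xi$, let $\omega_J$ be the product of the $\omega_\xi$ for $\xi\in J$, and let $\nu(J)$ be the largest weight in $J$, with $\nu(\emptyset)=0$.

For a real place $v$, let $\Eu_v$ be the Euler form of the tautological metric bundle on $P_n(v)$. It has degree $n$, and it is zero for odd $n$. An element $g$ multiplies it by the sign of $\det g$ at $v$, and its pullback by \eqref{eq:sum} is $\Eu_v\otimes\Eu_v$.

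\begin{defn}
Let $\cY$ be the collection of sets $Y$ of real places such that $\prod_{v\in Y}\mathrm{sgn}_v$ is trivial on $R^\times$. For $Y\in\cY$ and $n\geq1$, let $B^Y_n$ be the space of $\Gamma_n$-invariant forms on $X_n$ spanned by
\[
\prod_{v\in Y}\Eu_v\wedge\omega_J\qquad(\nu(J)\leq n).
\]
\end{defn}

Note that $\emptyset\in\cY$, and that every $Y\in\cY$ has even cardinality since $-1\in R^\times$. If $Y\neq\emptyset$ and $n$ is odd, then $B_n^Y=0$. In all other cases the displayed forms are a basis of $B^Y_n$. The pullback by \eqref{eq:sum} sends $B^Y_{a+b}$ to $B_a^Y\otimes B_b^Y$.

\subsection{The decomposition of the cohomology}

\begin{thm}[Blasius--Franke--Grunewald \cite{BFG}]\label{thm:BFG}
For $n\geq2$, the space $H^*(\SL_n(R))$ is the direct sum of the following two subspaces.
\begin{enumerate}
\item The space of $\SL_n(F\otimes\mathbb{R})$-invariant forms on the symmetric space of $\SL_n(F\otimes\mathbb{R})$, which injects into the cohomology.
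\item The cuspidal cohomology $H^*_{\mathrm{cusp}}$. It is a direct sum of copies of the spaces
\[
H^{*-|S_f|(n-1)}(\mathfrak{g},K_\infty;\pi_\infty),
\]
where $\pi$ runs over the cuspidal representations of $\SL_n(\mathbb{A}_F)$ such that $\pi_v$ is the Steinberg representation for $v\in S_f$, and has a non-zero vector fixed by the integral points of $\SL_n$ for $v\notin S$.
\end{enumerate}
\end{thm}

These spaces are finite dimensional \cite{BS}. The space in (1) is the cohomology of the compact dual. Thus it has as a basis the products of the $\omega_\xi$ of weight $2\leq m\leq n$ and, for even $n$, of the $\Eu_v$.

Let $U\subset R^\times$ be a complement to the roots of unity, regarded as a group of scalar matrices. Then $\SL_n(R)\times U$ is a normal subgroup of finite index in $\Gamma_n$. By the $S$-unit theorem, the forms $\omega_\xi$ of weight one give a basis of $H^1(U)$. Put
\[
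I_n\coloneqq(H^*_{\mathrm{cusp}})^{\Gamma_n}\otimes H^*(U)\quad(n\geq2),\qquad I_1\coloneqq0.
\]
Taking $\Gamma_n$-invariants in $H^*(\SL_n(R))\otimes H^*(U)$, we obtain
\begin{equation}\label{eq:decomp}
H^*(\Gamma_n)=\bigoplus_{Y\in\cY}B_n^Y\oplus I_n\qquad(n\geq1).
\end{equation}

\begin{lem}\label{lem:degree}
The space $I_n$ vanishes in degrees $<|S|(n-1)$. If $F=\Q$, it vanishes in degrees $<\lfloor n^2/4\rfloor+|S_f|(n-1)$.
\end{lem}

\begin{proof}
Every local component of a cuspidal representation of $\SL_n$ is unitary and infinite dimensional. At an archimedean place, such a representation has no cohomology in degrees below the real rank $n-1$ \cite[Chapter V, \S3]{BW}. The first claim follows from Theorem \ref{thm:BFG} and the K\"unneth formula. At a real place, a component of a cuspidal representation has no cohomology in degrees below $\lfloor n^2/4\rfloor$ \cite[Lemme 3.14]{Clo}, which gives the second claim.
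\end{proof}

Let $\cT_n$ be the Tits building of $F^n$.

\begin{lem}\label{lem:boundary}
The map from $H^*(\Gamma_n)$ to the equivariant cohomology $H^*_{\Gamma_n}(\cT_n)$ vanishes on $I_n$.
\end{lem}

\begin{proof}
Restriction to a subgroup of finite index is injective on equivariant cohomology, and $U$ acts trivially on $\cT_n$. Thus it is enough to show that $H^*_{\mathrm{cusp}}$ maps to zero in $H^*_{\SL_n(R)}(\cT_n)$.

Let $\overline{X}$ be the Borel--Serre bordification of the symmetric space of $\SL_n(F\otimes\mathbb{R})$, and let $\mathcal{B}$ be the product of the Bruhat--Tits buildings at the places in $S_f$. The group $\SL_n(R)$ acts properly and cocompactly on the contractible space $\overline{X}\times\mathcal{B}$. The boundary $\partial\overline{X}\times\mathcal{B}$ is covered by contractible faces with nerve $\cT_n$, so it has the same equivariant cohomology as $\cT_n$ \cite{BS}.

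A cuspidal class is represented by an equivariant cellular cochain on $\mathcal{B}$ with values in cuspidal differential forms. These forms are rapidly decreasing together with their derivatives. The stabilizers of the cells of $\mathcal{B}$ are arithmetic groups, for which such forms compute the cohomology with compact supports \cite[Theorem 5.2]{Bor}. Hence the class lifts to the equivariant cohomology of $\overline{X}\times\mathcal{B}$ relative to its boundary, and the claim follows.
\end{proof}

\section{The algebras dual to the invariant forms}\label{sec:alg}

For $Y\in\cY$, put
\[
A^Y\coloneqq\C\oplus\bigoplus_{n\geq1}\Hom(B^Y_n,\C),
\]
with the product dual to the pullback by \eqref{eq:sum}. Put $\ell\coloneqq1$ if $Y=\emptyset$, and $\ell\coloneqq2$ otherwise. Let $x$ be a variable of rank $\ell$ and degree $2|Y|$. For $\xi\in\Xi$ of weight $m$, let $y_\xi$ be an exterior variable of rank $0$ and degree $2m-1$, and write $y_J$ for the products of these. The pullback formulas of Section \ref{sec:review} identify $A^Y$ with the subalgebra
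\[
\mathrm{span}\{x^ky_J\mid k\ell\geq\nu(J)\}\subset\C[x]\otimes\Lambda(y_\xi\mid\xi\in\Xi).
\]
For $J\neq\emptyset$, put $z_J\coloneqq x^{\lceil\nu(J)/\ell\rceil}y_J$. We grade $\Tor^{A^Y}(\C,\C)$ by the rank and the total degree, as we graded $\cH(R)$. For a homogeneous element $u$, we write $[u]$ for a symbol of the same rank and of degree one more.

\begin{prop}\label{prop:Tor}
There is an isomorphism of bigraded vector spaces
\[
\Tor^{A^Y}(\C,\C)\simeq\bigl(\C\oplus\C[x]_{\mathrm{s}}\bigr)\otimes\C\bigl\langle[z_J]\mid J\neq\emptyset\bigr\rangle,
\]
where $\C[x]_{\mathrm{s}}$ denotes the line spanned by the symbol $[x]$, and $\C\langle\cdots\rangle$ is the tensor algebra.
\end{prop}

\begin{proof}
Write $A=A^Y$ and $\bar A=A/xA$. The algebra $A$ is a free module over the polynomial ring in $x$, with basis $1$ and the $z_J$. The product $z_Jz_{J'}$ is zero if $J$ and $J'$ meet. Otherwise it is $\pm x^kz_{J\cup J'}$, where
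\[
k=\min\bigl(\lceil\nu(J)/\ell\rceil,\lceil\nu(J')/\ell\rceil\bigr)\geq1.
\]
Hence the augmentation ideal of $\bar A$ has zero multiplication, and $\Tor^{\bar A}(\C,\C)$ is the tensor algebra on the $[z_J]$.

Let $P\subset A$ be the polynomial ring in $x$. Sending every $y_\xi$ to zero gives a retraction $A\to P$. It induces a map of complexes of $\bar A$-modules
\[
\C\otimes^{\mathbf{L}}_A\bar A\to\C\otimes^{\mathbf{L}}_P\C,
\]
where $\bar A$ acts on the target through its augmentation. The resolution $0\to A\xrightarrow{x}A\to\bar A\to0$ shows that this map is a quasi-isomorphism, and that the homology has basis $1$, $[x]$. The target is a complex of vector spaces, so it is the direct sum of its homology groups. Applying $\otimes^{\mathbf{L}}_{\bar A}\C$, we obtain the claim.
\end{proof}

\begin{cor}\label{cor:Tor}
The space $\Tor^{A^\emptyset}(\C,\C)$ vanishes in excess $<-1$, and its part of rank $n+1$ and degree $2n+1$ has dimension $a(n)$.
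\end{cor}

\begin{proof}
For $Y=\emptyset$, the symbol $[x]$ has rank one and excess $-1$. The symbol $[z_J]$ has rank $\nu(J)$ and excess
\[
\sum_{(v,m)\in J}(2m-1)-(2\nu(J)-1).
\]
This is non-negative, and it is zero only when $J$ has one element. Thus the part of excess $-1$ and rank $n+1$ has a basis indexed by the words in $\Xi$ of total weight $n$. There are $a(n)$ such words.
\end{proof}

\section{Cusp forms over $\Z[1/2]$}\label{sec:two}

In this section we use the explicit formula, following the method of Odlyzko and Mestre \cite{Mes}.

\begin{prop}\label{prop:two}
For $R=\Z[1/2]$, we have $I_n=0$ for $n\leq5$.
\end{prop}

\begin{proof}
Let $2\leq n\leq5$, and suppose that $\pi$ contributes to Theorem \ref{thm:BFG} (2). It occurs in the restriction of a unitary cuspidal representation $\Pi$ of $\GL_n(\mathbb{A}_\Q)$ \cite{LS}. The component $\Pi_2$ is a twist of the Steinberg representation. For odd $p$, the component $\Pi_p$ is a twist of an unramified representation. A Dirichlet character can have any prescribed restrictions to finitely many of the groups $\Z_p^\times$. After twisting, we may therefore assume that $\Pi$ is unramified at odd $p$ and an unramified twist of the Steinberg representation at $2$. Its conductor is then $2^{n-1}$.

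After a further twist by $|\det|^{it}$, the component $\Pi_\infty$ has the infinitesimal character of the trivial representation. By \cite[Lemmes 3.14 and 4.9]{Clo}, its $L$-factor is the product of the $\Gamma_\C(s+k/2)$ over the positive $k\in\{n-1,n-3,\dots\}$, multiplied for odd $n$ by $\Gamma_{\mathbb{R}}(s)$ or $\Gamma_{\mathbb{R}}(s+1)$. Write this factor as $\prod_{j=1}^n\Gamma_{\mathbb{R}}(s+\mu_j)$. Then $\mu_j\geq0$, and
\begin{equation}\label{eq:mu}
\sum_j\mu_j\leq2,\ 4,\ 6,\ 9\qquad\text{for }n=2,\ 3,\ 4,\ 5.
\end{equation}

The completed $L$-function of $\Pi$ is entire, and its zeros lie in the strip $0\leq\mathrm{Re}\,s\leq1$. Put $L\coloneqq\log2$ and
\[
f(u)\coloneqq\frac{\max(1-|u|/L,\,0)}{\cosh(u/2)}.
\]
The numerator is positive definite, and so is $\cosh(cu)/\cosh(u/2)$ for $|c|\leq1/2$. Hence $\int f(u)e^{(s-1/2)u}du$ has non-negative real part in the strip. Moreover, $f$ vanishes at $\log p^k$ for every prime power $p^k$. The explicit formula \cite{Mes} therefore gives
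\[
(n-1)\log2\geq\sum_{j=1}^nG(\mu_j),\qquad G(\mu)\coloneqq\log\pi+\int_0^\infty\left(\frac{f(u)e^{(1/2-\mu)u}}{\sinh u}-\frac{e^{-2u}}{u}\right)du.
\]
Since $\sinh u\leq ue^{u^2/6}$ and $\cosh(u/2)\leq e^{u^2/8}$, we have
\[
\frac{e^{(1/2-\mu)u}}{\sinh u\cosh(u/2)}\geq\frac{1}{u}\left(1+\Bigl(\frac12-\mu\Bigr)u-\frac{7u^2}{24}\right)\qquad(u>0).
\]
Let $\gamma$ be Euler's constant. By integration, we get for $\mu\geq0$
\[
G(\mu)\geq\log\pi+\gamma+\log(2L)-1+\Bigl(\frac12-\mu\Bigr)\frac{L}{2}-\frac{7L^2}{144}\geq1.198-0.347\mu.
\]
By \eqref{eq:mu}, the sum $\sum_jG(\mu_j)$ is at least $1.70$, $2.20$, $2.71$, $2.86$ for $n=2,3,4,5$. On the other hand, $(n-1)\log2$ is less than $0.70$, $1.39$, $2.08$, $2.78$. This is a contradiction.
\end{proof}

\begin{cor}\label{cor:star}
If $R$ satisfies $(*)$, then $I_n$ and the spaces $B_n^Y$ with $Y\neq\emptyset$ vanish in degrees $\leq2n$.
\end{cor}

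\begin{proof}
Under $(*)$, a non-empty $Y\in\cY$ has at least four elements, so $B^Y_n$ starts in degree $4n$ or higher. If $|S|\geq5$ and $n\geq2$, then $|S|(n-1)\geq2n+1$, and we apply Lemma \ref{lem:degree}. For $R=\Z[1/2]$ we apply Proposition \ref{prop:two} if $n\leq5$. If $n\geq6$, we apply Lemma \ref{lem:degree} and the inequality $\lfloor n^2/4\rfloor+n-1\geq2n+1$.
\end{proof}

\section{The proof of main theorems}\label{sec:proof}

We first compare the bar construction with the Tits building. For a composition $\alpha=(n_1,\dots,n_r)$ of $n$, let $\mathrm{Fl}_\alpha$ be the set of flags of type $\alpha$ in $F^n$. Let $L_\alpha\subset Q_\alpha\subset\Gamma_n$ be the block diagonal subgroup and the stabilizer of the standard flag. There are chain maps
\begin{equation}\label{eq:theta}
\bigotimes_{i=1}^rC_*(B\Gamma_{n_i})\to C_*(BL_\alpha)\to C_*(BQ_\alpha)\to C_*(\Gamma_n;\Q[\mathrm{Fl}_\alpha]).
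\end{equation}
The first is the shuffle map, and the last is given by the standard flag. They commute with the maps obtained by merging two adjacent parts of $\alpha$.

Place the term of $\alpha$ in degree $r$, and take the total complexes over all compositions of $n$. On the left we get the rank $n$ part of $\Barc C(R)$. On the right we get the complex $W_n$ of chains of $\Gamma_n$ with coefficients in the augmented chain complex of $\cT_n$, shifted by two. Thus we have a chain map
\[
\theta_n:(\Barc C(R))_n\to W_n,
\]
which is the identity on the term $\alpha=(n)$.

\begin{lem}\label{lem:lift}
Every class in $I_n$ is represented by the restriction to the words of length one of a cocycle on $(\Barc C(R))_n$.
\end{lem}

\begin{proof}
The term $\alpha=(n)$ is a subcomplex of $W_n$, and the quotient computes the equivariant homology of $\cT_n$. Hence there is an exact sequence
\[
H^{q+1}(W_n)\to H^q(\Gamma_n)\to H^q_{\Gamma_n}(\cT_n).
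\]
By Lemma \ref{lem:boundary}, a class in $I_n$ lifts to $H^{q+1}(W_n)$. We pull the lift back by $\theta_n$.
\end{proof}

Next we use a model of $C(R)$ on which differential forms can be integrated. Consider the simplicial sets
\[
(\mathrm{Sing}^\infty X_n\times E\Gamma_n)/\Gamma_n,
\]
where $\mathrm{Sing}^\infty$ denotes smooth singular simplices and $X_0$ is a point. By \eqref{eq:sum}, their union is a simplicial monoid. Its projection to $\bigsqcup B\Gamma_n$ is a weak equivalence, since $X_n$ is contractible. Let $C'(R)$ be its algebra of normalized chains. Then $\Barc C'(R)$ also computes $\cH(R)$.

A closed invariant form on $X_n$ defines a cocycle on $C'(R)$ by integration over the first component of a simplex. The shuffle map triangulates a product of two simplices. By Fubini's theorem, integration is therefore a homomorphism of differential graded algebras
\[
\rho^Y:C'(R)\to A^Y\qquad(Y\in\cY),
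\]
where $A^Y$ has zero differential. The forms in $B_n^\emptyset$ are invariant under all of $\GL_n(F)$. Defining $C'(F)$ with the same spaces $X_n$, we see that $\rho^\emptyset$ factors as
\begin{equation}\label{eq:factor}
C'(R)\to C'(F)\to A^\emptyset.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:all}]
Let $D$ be the graded dual of $\Barc C'(R)\otimes\C$. It is a differential graded algebra under concatenation, and its cohomology is the graded dual of $\cH(R)\otimes\C$. Let $\Omega^Y$ be the graded dual of $\Barc A^Y$. It is the tensor algebra on $\bigoplus_nB^Y_n[-1]$, and its cohomology is $\Ext_{A^Y}(\C,\C)$. The map $\rho^Y$ induces a homomorphism $\Omega^Y\to D$.

Let $\Omega^I$ be the tensor algebra on $\bigoplus_nI_n[-1]$, with zero differential. Apply Lemma \ref{lem:lift} to a homogeneous basis of each $I_n$, and pull the resulting cocycles back to $\Barc C'(R)$. This defines a homomorphism $\Omega^I\to D$. Together, these maps give a homomorphism of differential graded algebras
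\[
\Psi:\Omega\to D,
\]
where $\Omega$ is the free product of $\Omega^I$ and the $\Omega^Y$.

Filter $\Omega$ by the words of length at least $r$, and filter $D$ by the cochains which vanish on the words of length less than $r$. These filtrations are multiplicative, finite in each rank, and preserved by $\Psi$. On the associated graded of $\Omega$ the differential is zero, and we get the tensor algebra on
\[
\bigoplus_{n\geq1}\Bigl(\bigoplus_{Y\in\cY}B_n^Y\oplus I_n\Bigr)[-1].
\]
By the K\"unneth formula and finite dimensionality, the cohomology of the associated graded of $D$ is the tensor algebra on $\bigoplus_{n\geq1}H^*(\Gamma_n)[-1]$. On the generators, $\Psi$ induces the isomorphism \eqref{eq:decomp}. Thus $\Psi$ is a quasi-isomorphism.

Finally, a free product of augmented algebras is the direct sum of the tensor products of their augmentation ideals in which adjacent factors come from different algebras. By the K\"unneth formula again, the cohomology of $\Omega$ is the free product of the cohomologies of its factors.
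\end{proof}

\begin{prop}\label{prop:low}
\leavevmode
\begin{enumerate}
\item The map $\cH(R)\otimes\C\to\Tor^{A^\emptyset}(\C,\C)$ induced by $\rho^\emptyset$ is surjective.
\item If $R$ satisfies $(*)$, this map is bijective in negative excess.
\item $\cH(F)$ vanishes in excess $<-1$.
\end{enumerate}
\end{prop}

\begin{proof}
The dual of the map in (1) is the inclusion of a factor into the free product of Theorem \ref{thm:all}. This proves (1).

Assume $(*)$. By Corollary \ref{cor:star}, all generators of $\Omega^I$ and of the $\Omega^Y$ with $Y\neq\emptyset$ have excess at least $2$. Hence so do the augmentation ideals of their cohomologies. Consider a reduced word in the free product which has $k\geq1$ letters from these factors. It has at most $k+1$ letters from $\Ext_{A^\emptyset}(\C,\C)$, and each of them has excess at least $-1$ by Corollary \ref{cor:Tor}. The excess of the word is therefore at least $2k-(k+1)\geq0$. This proves (2).

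For $S$ large enough the ring $R$ satisfies $(*)$, because $F^\times$ contains elements with any prescribed signs. Since $\cH(F)$ is the direct limit of the $\cH(R)$, (3) follows from (2) and Corollary \ref{cor:Tor}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\cJ$ be the image of $\cH(R)\to\cH(F)$. It is a Hopf subalgebra containing $e$, and it vanishes in excess $<-1$ by Proposition \ref{prop:low} (3). By Lemma \ref{lem:hopf}, the excess zero part $\cA'$ of $\cJ/e\cJ$ is a Hopf subalgebra of $\cA(F)$. It is equal to the image of $\cA(R)$, and its weight one part is $R^\times\otimes\Q$. Hence Lemma \ref{lem:unram} gives
\[
\kappa(\cA')\subset\cO(\cU_R).
\]
By \eqref{eq:factor}, the surjection of Proposition \ref{prop:low} (1) factors through $\cJ\otimes\C$. Using Lemma \ref{lem:hopf} (2) and Corollary \ref{cor:Tor}, we get
\[
\dim\cA'_n=\dim\cJ_{n+1,2n+1}\geq a(n)=\dim\cO(\cU_R)_n.
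\]
Thus the inclusion is an equality, and (1) is proved.

Now assume $(*)$. By Proposition \ref{prop:low} (2) and Corollary \ref{cor:Tor}, the algebra $\cH(R)$ vanishes in excess $<-1$, and $\dim\cH_{n+1,2n+1}(R)=a(n)$. By Lemma \ref{lem:hopf} (2), $\cA(R)$ is a Hopf algebra and $\cA_n(R)\simeq\cH_{n+1,2n+1}(R)$. So $\kappa_R:\cA(R)\to\cO(\cU_R)$ is a surjection of Hopf algebras which have the same finite dimension in each weight. Hence it is an isomorphism, and (2) is proved.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:cyc}]
The first claim is Theorem \ref{thm:main} (1). The ring $\Z[1/2]$ satisfies $(*)$ by definition. For $N\geq3$, the field $\Q(\mu_N)$ has no real place and has $\varphi(N)/2$ complex places. Thus $|S|\geq5$ if $\varphi(N)\geq8$. This covers $N=11$ and all $N\geq13$ except $14$ and $18$. In these two cases there are three complex places and at least two finite places in $S$. Hence Theorem \ref{thm:main} (2) applies. The last claim follows since $\lambda_2$ is an isomorphism \cite{Del,Hir}.
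\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:St}]
By the Solomon--Tits theorem, $H_d(W_n)=H_{d-n}(\Gamma_n;\St_n)$. In view of Theorem \ref{thm:main}, it is enough to show that the three maps in \eqref{eq:theta} are quasi-isomorphisms. For the first this is the Eilenberg--Zilber theorem. Since $R$ is a principal ideal domain, $\Gamma_n$ acts transitively on $\mathrm{Fl}_\alpha$, so the third is a quasi-isomorphism by Shapiro's lemma.

For the second we use the standard argument with a central element (cf.\ \cite{NS}). Write $Q_\alpha=L_\alpha\ltimes N_\alpha$. Since $S_f\neq\emptyset$, the $S$-unit theorem gives a unit $u\in R^\times$ with $|\sigma(u)|>1$ for every embedding $\sigma:F\to\C$. Let $z$ be the central element of $L_\alpha$ whose $i$-th block is the scalar $u^{-i}$. The group $N_\alpha$ is torsion-free and nilpotent, so its rational homology is that of its rational Lie algebra. All eigenvalues of $z$ on this Lie algebra have absolute value greater than one. Hence $z-1$ is invertible on $H_q(N_\alpha;\Q)$ for $q>0$. On the other hand, the central element $z$ acts as the identity on $H_*(L_\alpha;H_q(N_\alpha;\Q))$. These groups therefore vanish for $q>0$, and the Hochschild--Serre spectral sequence finishes the proof.
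\end{proof}

\begin{rem}\label{rem:sharp}
Let $M$ be a product of $k$ distinct primes, and put $R=\Z[1/M]$. A newform of weight two and level $M$ with $a_p=1$ for all $p\mid M$ gives a non-zero class $c\in I_2$ of degree $k+1$. Such a form exists, for example, for $M=11$. Let $e^\vee$ be the class dual to $e$. In Theorem \ref{thm:all}, the word $e^\vee c\,e^\vee$ is non-zero and has excess $k-4$. Thus, when such a form exists and $|S|=k+1\leq4$, the conclusion of Theorem \ref{thm:main} (2) fails, while (1) still holds.
\end{rem}

\end{document}
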